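\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bP}{\mathbf P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfm}{\mathsf m}
\newcommand{\sfn}{\mathsf n}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
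\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hc}{hc}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title[Uniformization of unstable bundles on elliptic curves]{Uniformization of unstable bundles on elliptic curves\\ and affine character sheaves}
\author{Claude}
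\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group and $E$ a complex elliptic curve. For simply-connected $G$, Li and Nadler described the sheaves with nilpotent singular support on the semistable locus of $\Bun_G(E)$ by gluing character sheaves on reductive subgroups of the loop group. We extend this description to the whole stack, for every $G$ and every commutative ring of coefficients: the category $Sh_\N(\Bun_G(E))$ is equivalent to the cocenter of the universal affine Hecke category, and the Harder--Narasimhan filtration corresponds to the filtration by Newton points. This proves a conjecture of Ben-Zvi--Nadler and Li--Nadler--Yun. The equivalence is direct image along the map that sends a meromorphic $q$-difference equation to its bundle of solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
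Fix a connected complex reductive group $G$, an elliptic curve $E=\C^*/q^\Z$ with $0<|q|<1$, and a commutative ring $k$. We study the $\infty$-category $Sh_\N(\Bun_G(E))$ of complexes of sheaves of $k$-modules with singular support in the global nilpotent cone. It is the automorphic category of the Betti geometric Langlands program in genus one.

\subsubsection{Semistable bundles}
Looijenga observed that $G$-bundles on $E$ correspond to $q$-twisted conjugacy classes of holomorphic loops, see \cite{BG}. Li and Nadler \cite{LN} used this to cover the stack $G_E$ of semistable bundles of degree zero by finite-dimensional charts. For $G$ semisimple and simply-connected, their main theorem gives an equivalence
\begin{equation}\label{eq:LN}
Sh_\N(G_E)\simeq \lim_J Sh_\N(G_J/G_J).
\end{equation}
Here $J$ runs over the faces of an alcove, and $G_J$ is the Levi factor of the parahoric subgroup $\bP_J$ of the loop group $LG$. No unstable bundle lies in these charts.

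\subsubsection{The cocenter of the affine Hecke category}
Let $I^u$ be the pro-unipotent radical of an Iwahori subgroup $I\subset LG$. The universal affine Hecke category $\cH$ consists of the sheaves on $I^u\backslash LG/I^u$ that are locally constant on Bruhat cells. Its cocenter is $hh(\cH)=\cH\otimes_{\cH\otimes\cH^{op}}\cH$, and $\tr:\cH\to hh(\cH)$ is the universal trace. For $k=\C$, Li, Nadler and Yun \cite{LNY} constructed a semi-orthogonal decomposition of $hh(\cH)$ indexed by Newton points, whose first piece is the right hand side of \eqref{eq:LN}. It is conjectured in \cite[\S4]{BZN18} and \cite[Conjecture 1.5.1]{LNY} that the whole cocenter is equivalent to $Sh_\N(\Bun_G(E))$.

For $k=\C$, some equivalence between these categories can now be obtained by passing through the Langlands dual group, using the geometric Langlands theorem \cite{GLC} together with \cite{DT,BZNP}. That argument does not describe the functor geometrically or compare the two filtrations, and it requires characteristic zero. A geometric proof by degeneration to a nodal curve, based on \cite{NY}, was announced in \cite{LNY} and is cited as forthcoming in \cite{LNVY}.

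\subsection{Main results}
We take $LG$ to consist of \emph{convergent} meromorphic germs at $z=0$, and write $/'$ for the quotient by $q$-twisted conjugation. A germ $g$ is the multiplier of a bundle $\cE_g$ on $E$, so there is a correspondence
\[
I^u\backslash LG/I^u\ \xleftarrow{\ \delta\ }\ LG/'I^u\ \xrightarrow{\ \pi\ }\ \Bun_G(E).
\]
Let $\Bun^{\le n}\subset\Bun_G(E)$ be the open union of the Harder--Narasimhan strata of codimension at most $n$. Let $hh(\cH)_{\le n}$ be generated by the traces of the standard objects attached to straight pairs with Newton point $\nu$ satisfying $\langle2\rho,\nu\rangle\le n$ (Section~\ref{ss:hecke}). Fix a logarithm of $q$.

\begin{thm}[Theorem~\ref{main}]\label{intro:main}
For every connected reductive group $G$ and every commutative ring $k$, the functor $\pi_!\delta^*$ induces an equivalence of $\infty$-categories
\[
\Phi: hh(\cH)\xrightarrow{\ \sim\ }Sh_\N(\Bun_G(E)).
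\]
For each $n\ge0$, it identifies $hh(\cH)_{\le n}$ with $Sh_\N(\Bun^{\le n})$, embedded by extension by zero.
\end{thm}

The theorem can be put in the same form as \eqref{eq:LN}. Let $\cH_J\subset\cH$ be the Hecke category of $G_J$.

\begin{cor}\label{intro:lim}
Let $G$ be almost simple and simply-connected. Then $Sh_\N(\Bun_G(E))\simeq\lim_J hh(\cH_J,\cH)$ for every $k$. For $k=\C$ this reads
\[
Sh_\N(\Bun_G(E))\simeq\lim_J Sh_\N\Big(\frac{\bP_J^u\backslash LG/\bP_J^u}{G_J}\Big).
\]
\end{cor}

Indeed, the Tao--Travkin theorem, in the form proved for all coefficients in \cite[\S\S1.6, 2.1]{LNVY}, gives $hh(\cH)\simeq\colim_Jhh(\cH_J,\cH)$. This colimit is the limit along the right adjoints. For $k=\C$ its terms are identified with the displayed categories of parahoric character sheaves in \cite[\S1.3]{LNY}. Replacing $LG$ by $\bP_J$ in each term gives back the terms of \eqref{eq:LN}; see also Remark~\ref{rmk:LN}.

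\begin{rmk}
\begin{enumerate}
\item The functor $\Phi$ is modeled on the $p$-adic story. There, Zhu \cite{Zhu} relates the trace of Frobenius on the affine Hecke category to sheaves on isocrystals, and Gleason--Hamann--Ivanov--Louren\c co--Zou \cite{GHILZ} compare these with sheaves on $\Bun_G$ of the Fargues--Fontaine curve. Twisted traces are described by sheaves on the loop group itself in \cite{Tame}.
\item As in \cite{LNY}, we rely on the work of He and Nie on minimal length elements, but we do not use the decomposition of \cite{LNY}. Section~\ref{ss:levi} adapts the slope filtration and the Stokes data of $q$-difference equations \cite{RSZ}, and the $P$-alcove argument of \cite{GHKR}. The charts in Section~\ref{ss:charts} are twisted versions of those in \cite{LN}. Gluing local equations at $0$ and $\infty$ into an equation on $\mathbb P^1$ goes back to Birkhoff, and was recast in terms of filtered bundles on $E$ by Kontsevich and Soibelman.
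\end{enumerate}
\end{rmk}

\subsection{Applications}

\subsubsection{Betti geometric Langlands in genus one}
Let $\check G$ be the dual group, and $\mathrm{St}=\check B/\check B\times_{\check G/\check G}\check B/\check B$ its Steinberg stack. Dhillon and Taylor \cite{DT} construct a monoidal equivalence $\cH\simeq\IndCoh(\mathrm{St})$ over $\Z$. Over $\C$, Ben-Zvi, Nadler and Preygel \cite{BZNP} identify the cocenter of $\IndCoh(\mathrm{St})$ with $\IndCoh_{\check\N}(\mathrm{Locsys}_{\check G}(E))$. Combining these with Theorem~\ref{intro:main} gives the following.

\begin{cor}
For $k=\Z$ there is an equivalence $Sh_\N(\Bun_G(E))\simeq hh(\IndCoh(\mathrm{St}))$. For $k=\C$ there is an equivalence $Sh_\N(\Bun_G(E))\simeq\IndCoh_{\check\N}(\mathrm{Locsys}_{\check G}(E))$, constructed without using \cite{GLC}.
\end{cor}

An integral Langlands correspondence in genus one is thereby reduced to an integral version of \cite{BZNP}, which we do not prove. We also do not compare $\Phi$ with the functors of \cite{GLC} or \cite{NY}.

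\subsubsection{Independence of the curve}
Since $hh(\cH)$ does not involve $q$, the category $Sh_\N(\Bun_G(E))$ is independent of $E$ up to equivalence, for every $k$. In characteristic zero, F\ae rgeman and Kj\ae rsgaard \cite{FK} prove local constancy in every genus.

\subsection{Outline of the argument in an example}
Let $G=SL_2$. The cocenter is generated by the two finite Hecke categories and by the standard objects $\Delta_x$ for $x=\mathrm{diag}(z^m,z^{-m})$, $m>0$. The finite Hecke categories map to sheaves on $G_E$. The stack $IxI/'I$ classifies extensions
\[
0\to L^{-1}\to\cE\to L\to0,\qquad \deg L=m,
\]
together with a multiplier $cz^m$ for $L$. So $\Phi(\tr\Delta_x)$ is an Eisenstein series which, up to shift, corepresents the stalk at $L\oplus L^{-1}$. This shows that the image of $\Phi$ generates, and it computes the morphisms between objects with the same $m$.

To compare different values of $m$, we show that the costandard object $\nabla_x$ goes to a sheaf that vanishes off the single stratum $\{L\oplus L^{-1}\}$. We test it against the same uniformization made at $z=\infty$. The fiber product of the two uniformizations classifies $q$-difference equations on $\mathbb P^1$. The test is therefore an algebraic computation, and it reduces to the invertibility of the standard objects of $\cH$.

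\section{Preliminaries on Lie theory}

\subsection{Loop groups}
Let $Y$ be a reduced analytic space. We write $\cO$ for the sheaf on $Y$ of holomorphic germs along $Y\times\{0\}\subset Y\times\C$, and put $\cK=\cO[z^{-1}]$. We write $\cA$ for the sheaf of holomorphic functions on $Y\times\{0<|z|<\epsilon\}$, with $\epsilon$ chosen locally on $Y$. Set $LG=G(\cK)$. Statements about loops are made in such families, locally on $Y$. Our conventions on stacks and sheaves are in Appendix~\ref{app}.

Let $\sigma f(z)=f(qz)$. Twisted conjugation is $h\cdot g=hg\sigma(h)^{-1}$, that is, ordinary conjugation of $g\sigma$. For $g\in G(\cA)$, the sections of the bundle $\cE_g$ are the solutions of $f=g\sigma(f)$. Thus $\cE_{z^j}$ has degree $j$, and the isomorphisms $\cE_{g'}\to\cE_g$ are the $h\in G(\cA)$ with $g=h\cdot g'$.

Fix $T\subset B\subset G$. For $a\in\ft_\R$ put $\partial_a=z\partial_z+\ad a$. It acts on the affine root space $\fg_\beta=\fg_\alpha z^j$ by $\beta(a)=\alpha(a)+j$. It generates the flow $\rot_a(t):g(z)\mapsto t^ag(tz)t^{-a}$, which preserves all Bruhat cells. The non-negative, zero and positive eigenspaces of $\partial_a$ define groups $\bP_J$, $G_J$ and $\bP_J^u$, which depend only on the facet $J$ containing $a$. The fundamental alcove $C$ gives $I$. For a face $J$ of $C$, let $B_J=I\cap G_J$, with unipotent radical $N_J$, and let $W_J$ be the Weyl group of $G_J$.

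Let $\tW$ be the extended affine Weyl group, with length $\ell$ and lifts $\dot w\in G[z^{\pm1}]$. The Newton point $\nu_x$ of $x\in\tW$ is defined by $x^m=z^{m\nu_x}$ for sufficiently divisible $m$. For $g\in IwI$ put $\ell(g)=\ell(w)$. This function is subadditive, so
\[
\sfn(g)=\lim_{m\to\infty}\tfrac1m\,\ell\big(g\,\sigma(g)\cdots\sigma^{m-1}(g)\big)
\]
exists and is invariant under twisted conjugation by $LG$.

\subsection{Straight pairs}

\begin{defn}
A \emph{straight pair} $(J,x)$ consists of a face $J$ of $C$ and an element $x\in\tW$ that permutes the positive roots of $G_J$ and satisfies $\ell(x^m)=m\ell(x)$ for all $m\ge1$.
\end{defn}

The length condition says that every $x$-orbit of affine roots changes sign at most once. It implies $\ell(x)=\langle2\rho,\bar\nu_x\rangle$, where $\bar\nu_x$ is the dominant conjugate. Everything below applies equally to the $\tW$-conjugates of a straight pair.

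\begin{thm}[\cite{HN}, {\cite[Theorem 2.3]{He}}]\label{HN}
Every $w\in\tW$ can be carried to an element $ux$, with $(J,x)$ a straight pair and $u\in W_J$, by a sequence of conjugations by simple reflections none of which increases the length.
\end{thm}

Given a straight pair, put $\nu=\nu_x$. Let $M$ be the centralizer of $\nu$, and $P^\pm=MN^\pm$ the parabolic subgroups with $\pm\alpha(\nu)>0$ on $N^\pm$. Write
\[
\bP=\bP_J,\qquad \bP_M=\bP\cap LM,\qquad I_\pm=I\cap LN^\pm,\qquad O=\bP\dot x\bP .
\]
For a second pair $(J',x')$ we use the same letters with primes.

\begin{lem}\label{straight}
\begin{enumerate}
\item $G_J\subset LM$, and $\dot x$ normalizes $\bP_M$. Moreover $\dot xI_+\dot x^{-1}\subset I_+$ and $\dot x^{-1}I_-\dot x\subset I_-$. We have $\bP=I_+\bP_MI_-$ and $O=I_+\bP_M\dot xI_-$.
\item $O=\coprod_{u\in W_J}IuxI$ and $O^m=\bP\dot x^m\bP$. The orbits of $\bP^u\times\bP^u$ on $O$ are indexed by $G_J\dot x$.
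\item $\sfn=\ell(x)$ on $O$, and $\sfn<\ell(x)$ on $\overline O-O$.
\item Every point of $LG$ is twisted conjugate to a point of $O$ for some straight pair.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $m$ divisible, $x^m\beta=\beta+m\alpha(\nu)$. So an orbit is periodic if $\alpha(\nu)=0$, and then has constant sign. If $\alpha(\nu)>0$ it passes from negative to positive, and if $\alpha(\nu)<0$ it does the opposite. The roots of $G_J$ have periodic orbits. This gives the inclusions. The Iwahori factorization holds for germs because $B\subset N^+MN^-$, and the formula for $O$ follows.

(2) holds because $x$ normalizes $G_J$ and $\ell(ux^m)=\ell(u)+m\ell(x)$.

(3) The first claim follows from (2). The boundary $D=\overline O-O$ satisfies $\dim D/\bP\le\ell(x)-1$. Hence $\dim D^m/\bP\le m(\ell(x)-1)$, and $\ell\le m(\ell(x)-1)+\dim\bP/I$ on $D^m$.

(4) The product $g_0g_1$ is twisted conjugate to $g_1\sigma(g_0)$. So a point of $IwI$ is conjugate into $IswsI$ if $\ell(sws)=\ell(w)$, and into $IswsI\cup IswI$ if $\ell(sws)<\ell(w)$. Apply Theorem~\ref{HN} and induct on $\ell(w)$.
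\end{proof}

\section{Preliminaries on singular support}

We use \cite{KS}, extended to unbounded complexes as in \cite{RS}. Singular support depends only on the underlying sheaf of abelian groups. A sheaf is \emph{nilpotent} if its singular support lies in the relevant nilpotent cone. Besides the estimates for smooth pullback and proper direct image, we need the following standard facts.
\begin{enumerate}
\item[(S1)] A closed conic bound on singular support is preserved by limits and colimits.
\item[(S2)] Let $\R_{>0}$ act on a vector space $V$ with positive weights, and let $i$ and $p$ be the zero section and the projection of $Z\times V$. On conic sheaves, $p_*\simeq i^*$ and $p_!\simeq i^!$.
\item[(S3)] All sheaves with singular support in a fixed closed conic subanalytic isotropic set are locally constant on the strata of one stratification. On such sheaves, $f^!$ commutes with direct sums for any analytic map $f$. If the set and $f$ are algebraic, so does $f_*$.
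\end{enumerate}
For the last two assertions, triangulate; the functors are then computed by finite limits of stalks. The nilpotent cones that we use are isotropic, see \cite{MV,Gi}.

\subsection{Two estimates}

\begin{lem}\label{relative}
Let $p:Z\times Y\to Z$ be a projection of manifolds, and $\Lambda\subset T^*Z$ closed and conic. If $SS(F)\subset\Lambda\times T^*Y$, then $SS(p_*F)$ and $SS(p_!F)$ lie in $\Lambda$.
\end{lem}

\begin{proof}
For a relatively compact open $V\subset Y$, the sheaves $F_{Z\times V}$ and $R\Gamma_{Z\times V}F$ satisfy the same bound by \cite[Corollary 6.4.5]{KS}, and $p$ is proper on their supports. Exhaust $Y$ and use (S1).
\end{proof}

\begin{lem}\label{conic}
In the setting of \textup{(S2)}, assume the weights are integers. Let $\Lambda\subset T^*(Z\times V)$ be closed and conic, with $\Lambda|_{Z\times0}=\Lambda_Z\times V^*$. Let $F$ be a conic sheaf with $SS(F)\subset\Lambda$ away from $Z\times0$. Then $SS(F)\subset\Lambda$ if and only if $SS(i^*F)\subset\Lambda_Z$.
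\end{lem}

\begin{proof}
Let $j$ be the complement of $i$. Since $SS(i_*i^*F)=SS(i^*F)\times V^*$, it suffices to show $SS(j_!j^*F)\subset\Lambda$. Let $\mathbb S\subset V$ be the unit sphere, and consider the proper map
\[
\beta:Z\times\mathbb S\times\R\to Z\times V,\qquad (y,v,t)\mapsto(y,t\cdot v).
\]
Then $j_!j^*F=\beta_!(F|_{Z\times\mathbb S}\boxtimes k_{(0,\infty)})$. If $(\zeta,\eta)\in SS(j_!j^*F)$ lies over $(y,0)$, the proper estimate gives $v\in\mathbb S$ with $(\zeta,0)\in SS(F|_{Z\times\mathbb S})$ at $(y,v)$. So $(\zeta,0)\in SS(F)\subset\Lambda$ at $(y,t\cdot v)$ for all $t>0$. Letting $t\to0$ gives $\zeta\in\Lambda_Z$.
\end{proof}

\subsection{The horocycle transform}
Let $L$ be a connected reductive group, and $\theta$ an automorphism preserving a Borel subgroup $B_L$ with unipotent radical $N_L$. The group $L$ acts on $Y=L\theta$ by conjugation. Pullback and $!$-direct image along $N_L\backslash Y/N_L\leftarrow Y/N_L\to Y/L$ define a functor $\ch$. Its right adjoint $\hc$ is, up to shift, the averaging functor $\Av_*$ for left translation by $N_L$. We call a sheaf on $N_L\backslash Y/N_L$ \emph{monodromic} if it is locally constant on Bruhat cells. In characteristic zero the next result is essentially in \cite{MV}.

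\begin{prop}\label{horo}
\begin{enumerate}
\item The functor $\hc$ is conservative.
\item The functor $\ch$ takes monodromic sheaves to nilpotent sheaves. A sheaf $K$ is nilpotent if and only if $\hc K$ is monodromic.
\item The functor $\hc$ commutes with direct sums of nilpotent sheaves.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose $\hc K=0$. Let $\Spr$ be the Springer sheaf on $L$ with $\Z$-coefficients, and let $*$ denote $!$-convolution. We work with non-equivariant sheaves. For any $F\in Sh(Y)$, the sheaf $\Spr*F$ is the $!$-direct image of a sheaf on $L/B_L\times Y$ that is equivariant for the tautological family of unipotent radicals. Locally on $L/B_L$, conjugation makes this family constant and preserves the pullback of $K$. Hence $\Hom(\Spr*F,K)=0$.

The fundamental class of $L/B_L$ gives a map $\delta_1\to\Spr$ from the skyscraper at $1$. It is nonzero modulo every prime, so its cone $Q$ is perverse over every prime field. By Artin vanishing, the convolution power $Q^{*m}$ lies in ${}^pD^{\ge0}$ over every prime field. Its stalk at $1$ is therefore a perfect complex of Tor-amplitude $\ge-\dim L$. So the natural map $Q^{*m}[-m]\to\delta_1$ vanishes for $m>\dim L$, and $\delta_1$ is a retract of its cone. That cone is a finite extension of sheaves of the form $\Spr*(-)$. Thus $\Hom(F,K)=0$ for all $F$, and $K=0$.

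(2) Trivialize $T^*Y$ using left translations. A monodromic sheaf $A$ has singular support in $Y\times\mathfrak b_L^\perp$. Up to shift, $\ch A$ is the direct image of $(l,y)\mapsto A(l^{-1}yl)$ along $L\times Y\to Y$, so it is nilpotent by Lemma~\ref{relative}. If $K$ is nilpotent, the same lemma shows that the covectors of $\Av_*K$ are nilpotent. They also lie in $\fn_L^\perp$, and hence in $\mathfrak b_L^\perp$. So $\hc K$ is monodromic.

Conversely, let $\hc K$ be monodromic. Let $K'\to K$ be the universal map from the cocomplete subcategory generated by the sheaves $\ch A$ with $A$ monodromic. Then $K'$ is nilpotent. The horocycle transform of the cone is monodromic and right orthogonal to all monodromic sheaves, so it is zero. By (1), $K=K'$.

(3) follows from (S3).
\end{proof}

\subsection{Harder--Narasimhan strata}
Let $\nu$ be a rational coweight, with $M$ and $P^\pm$ as above, and put $n=\langle2\rho,\bar\nu\rangle$. Let $\cM_\nu$ be the stack of semistable $M$-bundles of slope $\nu$, and let $\cP_\nu=\Bun_{P^-}\times_{\Bun_M}\cM_\nu$. Both depend only on $\bar\nu$. We have maps
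\[
\cM_\nu\xleftarrow{\ \sfm\ }\cP_\nu\xrightarrow{\ \sfp\ }\Bun_G(E),\qquad \iota_\nu:\cM_\nu\to\Bun_G(E).
\]
The stratum $\Bun^\nu$ of bundles with Harder--Narasimhan slope $\bar\nu$ has codimension $n$ and is closed in $\Bun^{\le n}$ \cite{AB,Sch}. On $E$, a semistable bundle of positive degree has no $H^1$, and one of negative degree has no $H^0$. This has the following consequences.

The stratum $\Bun^\nu$ is a unipotent gerbe over $\cM_\nu$, with section $\iota_\nu$. The map $\sfp$ is representable, separated, and smooth of relative dimension $n$. The map $\sfm$ is an iterated affine bundle, contracted to its zero section by the central cocharacter $\nu$. So on smooth charts it is a projection $Z\times V\to Z$ as in (S2), with $V=H^1(E,\fn^-_\cE)\simeq\C^n$, and every sheaf on $\cP_\nu$ is conic. Finally, $\sfp^{-1}(\Bun^\nu)$ is smooth, conic, of codimension $n$, and contains the zero section, so it equals the zero section. The rest of $\cP_\nu$ maps to $\Bun^{<n}$.

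Put $\Eis_\nu=\sfp_!\sfm^*$.

\begin{prop}\label{strata}
\begin{enumerate}
\item The functor $\Eis_\nu$ is fully faithful, with right adjoint $\iota_\nu^*[2n]$. Its values vanish outside $\Bun^\nu\cup\Bun^{<n}$.
\item A sheaf $F$ on $\Bun_G(E)$ is nilpotent if and only if all $\iota_\nu^*F$ are nilpotent.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The right adjoint $\sfm_*\sfp^!$ is computed by (S2). By base change to $\Bun^\nu$, the unit is that of the smooth map $\cM_\nu\to\Bun^\nu$, which induces an equivalence on sheaves.

(2) At an $M$-bundle $\cE$, a covector on $\Bun_G(E)$ is an element of $H^0(\fm_\cE)\oplus H^0(\fn^+_\cE)$. It is nilpotent exactly when its first component is. So Lemma~\ref{conic} applies to $\sfp^*F$, with $\Lambda$ the pullback of the nilpotent cone. Induct on $n$.
\end{proof}

\section{Twisted conjugacy classes in the loop group}

For a straight pair, put
\[
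U=O/'\bP,\qquad U_M=\bP_M\dot x/'\bP_M,\qquad \cL=G_J\dot x/'G_J.
\]
There are projections $\lambda:U\to\cL$ and $\lambda_M:U_M\to\cL$. Proposition~\ref{horo} applies to $\cL$, with $\theta=\dot x\sigma$.

\subsection{Difference equations}
We call $\psi=g\sigma$, with $g\in GL_d(\cK)$, \emph{pure of slope $\mu$} if $\psi^m\Lambda=z^{m\mu}\Lambda$ for some lattice $\Lambda$ and some $m\ge1$.

\begin{lem}\label{qdiff}
\begin{enumerate}
\item If $\mu>0$, then $\psi$ fixes no nonzero vector of $\cK^d$.
\item If $\mu=0$, then every formal Laurent series fixed by $\psi$ converges.
\item If $\mu\le0$, then every vector of $\cA^d$ fixed by $\psi$ lies in $\cK^d$. If $\mu<0$, then $1-\psi^{-m}$ is bijective on $\cA^d/\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $m=1$ and $\Lambda=\cO^d$. For (1), compare orders of vanishing. For the rest use the norms $\sum_j\|f_j\|\epsilon^j$, where $\|f_j\|$ is a supremum over a small open set of parameters.

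If $\mu=0$, then $\psi$ has norm at most $c|q|^r$ on $z^r\Lambda$, with $c$ independent of $r$ and of small $\epsilon$. So for large $r$, the operator $1-\psi$ is bijective on $z^r\Lambda$. It is injective on the completion, as one sees from the leading coefficient. Apply this to the tail of a formal fixed vector to get (2).

If $\mu\le0$, then $\psi^{-1}$ likewise has norm at most $c|q|^r$ on $\cA^d/z^{-r}\Lambda$ for all small $\epsilon$. So $1-\psi^{-1}$ is bijective there for large $r$. If $\mu<0$, then $\psi^{-1}$ is also nilpotent on $z^{-r}\Lambda/\Lambda$. This proves (3).
\end{proof}

Let $g\in\bP_M\dot x$. On a representation of $M$ of $\nu$-weight $\mu$, the operator $g\sigma$ is pure of slope $\mu$; any lattice stable under $\bP_M$ and $\sigma$ will do. In particular, after pullback to $\C^*/q^{m\Z}$ the adjoint bundle of $\cE_g$ has a multiplier in $GL_d(\cO)$, and so is semistable \cite{BG,RSZ}. We obtain a map $\rho_M:U_M\to\cM_\nu$.

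\subsection{Reduction to a Levi subgroup}\label{ss:levi}

\begin{prop}\label{levi}
\begin{enumerate}
\item There is an isomorphism $U\simeq U_M\times_{\cM_\nu}\cP_\nu$, compatible with the maps to $\cL$ and to $\Bun_G(E)$. Let $\rho:U\to\cP_\nu$ be the projection.
\item For two straight pairs, $U\times_{LG/'LG}U'$ is empty if $\bar\nu\ne\bar\nu'$, and equals $U\times_{\cP_\nu}U'$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\Omega\subset(G/P^-)(\cK)$ be the $\bP$-orbit of the base point. Root coordinates identify $\Omega\simeq I_+\simeq\cO^d$. An element $p\in\bP$ acts by $f\mapsto F_p(z,f(z))$, with $F_p$ holomorphic near $\{0\}\times\C^d$. To see this, apply the Iwahori factorization to the family of constant $f$, and note that the action is pointwise in $z$.

For $g\in O$, the element $g\sigma$ preserves $\Omega$ by Lemma~\ref{straight}(1). Write $(g\sigma)^m=p_1z^{m\nu}p_2\sigma^m$. The middle factor multiplies each coordinate by a positive power of $z$. So $(g\sigma)^m$ acts by
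\[
f\longmapsto c+zF(z,f(q^mz))
\]
with $c$ constant in $z$ and $F$ holomorphic. On a small disc this is a contraction of a ball around $c$. It therefore has a unique fixed germ, which is holomorphic in the parameters and is fixed by $g\sigma$. In other words, a unique element of $I_+$ conjugates $g$ into $O\cap LP^-=\bP_M\dot xI_-$. Hence
\[
U\simeq\bP_M\dot xI_-/'\bP_MI_- .
\]

Now fix $g\in\bP_M\dot x$ and put $\phi=g\sigma$. By Cartan's Theorem B, the $P^-$-bundles lifting $\cE_g$ form the quotient of $N^-(\cA)\phi$ by conjugation by $N^-(\cA)$. So we must show that for each $y\in N^-(\cA)$ there is exactly one coset $hI_-$ with $h^{-1}y\phi h\in\phi I_-$. Such cosets are the fixed points of
\[
hI_-\longmapsto(\phi^{-1}y^{-1}h\phi)I_- .
\]
The filtration of $N^-$ by $\nu$-weights presents $N^-(\cA)/I_-$ as a tower of torsors under groups $\cA^d/\Lambda$. On each of them our map is affine, with linear part $\phi^{-1}$, and $\phi$ is pure of negative slope. By Lemma~\ref{qdiff}(3) there is a unique fixed point.

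(2) Take $g\in\bP_M\dot xI_-$ and $g'\in\bP'_{M'}\dot x'I'_-$, and let $h\in G(\cA)$ satisfy $g=h\cdot g'$. A representation $V$ of $G$ has increasing filtrations by $\nu$-weights and by $\nu'$-weights, preserved by $g$ and $g'$ respectively. The image of $h$ in $\End V$ is fixed by $\psi(h)=g\sigma(h)g'^{-1}$. The induced filtration of $\End V$ has pure graded pieces, and its part of slope $\le0$ consists of the filtered maps.

If $h$ is meromorphic, then $h$ and $h^{-1}$ are filtered for every $V$, by Lemma~\ref{qdiff}(1). This means that $\bar\nu=\bar\nu'$ and that $h$ respects the parabolic reductions. Conversely, if $h$ respects the reductions, then Lemma~\ref{qdiff}(3), applied to one graded piece after another, shows that $h^{\pm1}$ is meromorphic.
\end{proof}

\subsection{\'Etale charts}\label{ss:charts}
The element $x$ preserves the facet of $M$ that defines $\bP_M$, so it fixes its barycenter modulo the center. Choose accordingly a rational point $a$ such that $\partial_a$ defines $\bP_M$ and commutes with $\dot x\sigma$ on $L\fm$.

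Let $s\in T\dot x\sigma$. For divisible $m$, the power $s^m$ acts on $L\fm$ as an element of $T\times\C^*$ with rotation part $q^m$. So $\Ad s$ is diagonalizable on $\fm[z^{\pm1}]$, with finite-dimensional eigenspaces, and its set $\Sigma$ of eigenvalues is a finite union of cosets of $q^\Z$. The fixed algebra of $s^m$ is reductive \cite[\S5.1]{LN}, and $s$ acts on it with finite order. Hence the fixed algebra $\fh$ of $s$ is the Lie algebra of a connected reductive group $H\subset M[z^{\pm1}]$.

The grading of $\fh$ by $\partial_a$ is inner. It defines a parabolic subgroup $Q\subset H$ with Levi factor $L$ and unipotent radical $Q^u$, where $\fq=\fh\cap\mathrm{Lie}\,\bP_M$ and $\fl=\fh\cap\fg_J$. We call $s$ \emph{non-resonant} if $\fh=\fl$.

Let $\fh_\epsilon$ consist of the $X\in\fh$ for which all eigenvalues of $\ad X(1)$ on $\fm$ have modulus less than $\epsilon$. Put $\fq_\epsilon=\fq\cap\fh_\epsilon$ and $\fl_\epsilon=\fl\cap\fh_\epsilon$. Take $\epsilon$ so small that
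\begin{equation}\label{eq:eps}
(\xi,c)\mapsto e^\xi c\quad\text{is injective on }\{|\xi|<2\epsilon\}\times\Sigma .
\end{equation}
The map $X\mapsto e^Xs$ gives a commutative diagram
\begin{equation}\label{eq:chart}
\vcenter{\xymatrix{
\fl_\epsilon/L\ar[d]&\fq_\epsilon/Q\ar[l]\ar[r]\ar[d]&\fh_\epsilon/H\ar[d]\\
\cL&U_M\ar[l]_{\lambda_M}\ar[r]^{\rho_M}&\cM_\nu .}}
\end{equation}

\begin{prop}\label{charts}
\begin{enumerate}
\item The vertical maps are \'etale, and the outer two identify the nilpotent cones. The left square is cartesian.
\item As $s$ varies, the left vertical maps cover $\cL$.
\item The right vertical maps cover $\cM_\nu$ when $s$ runs over the non-resonant elements for all conjugates of straight pairs with Newton point $\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The tangent complex of $\cM_\nu$ at $e^Xs$ is $1-\Ad(e^Xs)$ acting on holomorphic maps $\C^*\to\fm$. The summand $\fh$ is quasi-isomorphic to the tangent complex of $\fh/H$. On the complementary summand the kernel vanishes, by \eqref{eq:eps} and projection to the eigenspaces of $s$. The cokernel then vanishes by Riemann--Roch. So the map is \'etale. It identifies the cotangent fiber $H^0(\fm_\cE)$ with the centralizer of $X$ in $\fh$, and hence matches nilpotent elements. The same argument applies to $\cL$.

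Let $X\in\fl_\epsilon$ and $\phi_0=e^Xs$. The exponential identifies $X+\mathrm{Lie}\,Q^u$ with $Q^ue^X$. For the left square to be cartesian, we need each $\phi\in\bP_M^u\phi_0$ to admit a unique coset $hQ^u\subset\bP_M^u$ with $h^{-1}\phi h\in Q^u\phi_0$. Such cosets are the fixed points of $h\mapsto\phi h\phi_0^{-1}$. The grading by $\partial_a$ presents the formal completion of $\bP_M^u/Q^u$ as a tower of affine bundles. On the fibers the linear part of this map is $\Ad\phi_0$, acting on graded pieces of $L\fm/\fh$, where it does not have the eigenvalue $1$. So there is a unique formal fixed coset. A representative $h$ intertwines two convergent elements of $\bP_M\dot x\sigma$, so it converges by Lemma~\ref{qdiff}(2).

(2) By Jordan decomposition, an element of $G_J\dot x\sigma$ is $e^Xs$, where $s$ acts semisimply on $\fg_J$ and $X$ is nilpotent and fixed by $s$. By Steinberg's theorem, $s$ is conjugate to an element preserving $(B_J,T)$, that is, to an element of $T\dot x\sigma$.

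(3) The images of the charts are open, and every semistable bundle specializes to a polystable one \cite{Ra}. So it suffices to write a polystable $\cE\in\cM_\nu$ as $\cE_s$ with $s$ non-resonant.

The $M_{ad}$-bundle induced by $\cE$ has a flat unitary connection \cite{RaS}. On $\C^*$ it has a trivialization in which the connection is $\partial_a$, for some $a\in\ft_\R$. After changing $a$ by a coweight of $M_{ad}$, this trivialization lifts to $\cE$. The resulting $s=g\sigma$ commutes with $\partial_a$, and acts unitarily, hence semisimply, on $\ker\partial_a\subset L\fm$. Holomorphic sections of a flat unitary bundle are parallel, so the fixed algebra of $s$ lies in $\ker\partial_a$.

Move $a$ in the direction of $\nu$ so that no affine root outside $M$ vanishes at $a$. Choose an alcove whose closure contains $a$, and let $J$ be the face containing $a$. Then $\fg_J=\ker\partial_a\subset L\fm$. Conjugating by $G_J$, we may assume that $s$ preserves $(B_J,T)$. So $g=\dot xe^{f}$, for an element $x$ of the extended affine Weyl group of $M$ and a holomorphic $f:\C^*\to\ft$. Since $s$ commutes with $\partial_a$, the non-constant part $\sum_{j\ne0}f_jz^j$ of $f$ is central. We remove it by conjugating with a central loop, whose logarithm has coefficients $-f_j/(1-q^j)$. Thus $s\in T\dot x\sigma$.

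Moreover $x$ moves $a$ by a central translation. So $\nu_x$ is central in $M$, and equals the slope $\nu$. For every affine root, $(x^j\beta)(a)=\beta(a)+j\alpha(\nu)$. Together with the choice of $a$ and the fact that $x$ preserves $B_J$, this shows that every $x$-orbit changes sign at most once. So $(J,x)$ is conjugate to a straight pair, and $s$ is non-resonant.
\end{proof}

\subsection{Parahoric induction and restriction}
Define $\Ind=\rho_{M!}\lambda_M^*$, with right adjoint $\Res=\lambda_{M*}\rho_M^!$. The first part of the next proposition shows that these make sense.

\begin{prop}\label{indres}
\begin{enumerate}
\item Locally on $\cM_\nu$ in the smooth topology, $\rho_M$ is a disjoint union of proper maps $\rho_i$ of analytic spaces. Each $\rho_{i*}\lambda_M^*$ preserves nilpotent sheaves, and hence so does $\Ind$.
\item The functors $\lambda_{M*}$ and $\lambda_*$ commute with direct sums.
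\item The functor $\Res$ preserves nilpotent sheaves and commutes with their direct sums.
\item If $F\in Sh(\cM_\nu)$ has $\Res F=0$ for all straight pairs with Newton point conjugate to $\nu$, then $F=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a non-resonant chart $\fh_\epsilon\to\cM_\nu$ centered at $s$, possibly for another pair. By Proposition~\ref{levi}(2), all isomorphisms between the $M$-bundles involved are meromorphic. So the base change of $\rho_M$ is
\[
\{(X,y)\in\fh_\epsilon\times LM/\bP_M:\ e^Xs\star y=y\},\qquad\text{where }\phi\star y=\phi y(\dot x\sigma)^{-1}.
\]
By \eqref{eq:eps}, every subspace of $\fm[z^{\pm1}]$ stable under $e^Xs$ is stable under $s$. Hence, for $(X,y)$ in this set, $s\star y$ and $y$ have the same parahoric subalgebra. They lie in the same connected component, so they are equal.

Thus $y$ is fixed by $s^m$, which acts as an element of $T\times\C^*$ with rotation part $q^m$. The Zariski closure of the powers of this element contains a one-parameter group $\rot_b$. The fixed locus of $\rot_b$ is a disjoint union of partial flag varieties of a reductive group. This gives the decomposition into proper maps.

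By Proposition~\ref{charts}, $U_M$ and $\lambda_M$ are smooth. Let $K$ be nilpotent. A covector $\xi$ in $SS(\rho_{i*}\lambda_M^*K)$ pulls back, at some point of $U_M$, to the pullback of a nilpotent covector on $\cL$. In a chart \eqref{eq:chart} through that point, this says that $\xi\in\fq$ has nilpotent image in $\fl$. So $\xi$ is nilpotent.

(2) In the charts, $\lambda_M$ is $\fq_\epsilon/Q\to\fl_\epsilon/L$, and a central cocharacter of $L$ contracts the fibers. By (S2), $\lambda_{M*}$ is a $*$-restriction. The same holds for $U\to U_M$, which is a base change of $\sfm$.

(3) In the charts, $\Res$ is parabolic restriction from $\fh_\epsilon/H$ to $\fl_\epsilon/L$. Since $\fh_\epsilon$ is star-shaped, nilpotent sheaves on it extend to nilpotent sheaves on $\fh/H$ \cite[\S6.1]{LN}. Parabolic restriction for Lie algebras preserves nilpotent sheaves, for any coefficients \cite[\S4.3]{LN}. The claim about sums follows from (2) and (S3).

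(4) In a non-resonant chart, $\Res F$ is the pullback of $F$. Apply Proposition~\ref{charts}(3).
\end{proof}

\subsection{Representability}
A subset of $LG$ is \emph{bounded} if it is a closed finite union of Bruhat cells.

\begin{prop}\label{rep}
For bounded $X$, the map $\pi:X/'I^u\to\Bun_G(E)$ is representable by separated analytic spaces.
\end{prop}

\begin{proof}
By Proposition~\ref{charts}(3), every $G$-bundle has a multiplier $b_0\in G[z^{\pm1}]$. Laurent polynomials surject onto $H^1(E,\fg_\cE)$, by density. Multiplying $b_0$ by finitely many factors $\exp(t_ie_iz^{j_i})$, with each $e_i$ nilpotent or zero, and by a constant central element, we cover $\Bun_G(E)$ by smooth charts $Z$ given by families $b:Z\to G[z^{\pm1}]$ of bounded degree. Here we use that the nilpotent elements span $[\fg,\fg]$, and that the constants span $H^1$ of the center.

Let $\mathcal R$ be the stack of $G$-bundles $\mathcal F$ on $\mathbb P^1$ with an $I^u$-level structure at $0$ and an isomorphism $\sigma^*\mathcal F\simeq\mathcal F$ over $\C^*$. We bound the pole of this isomorphism by $X$ at $0$, and by the degree of $b$ at $\infty$. By GAGA, $\mathcal R$ is the analytification of an algebraic stack.

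A point of the analytic stack $Z\times_{\Bun_G(E)}\mathcal R$ includes a trivialization of $\mathcal F|_{\C^*}$ in which the isomorphism is $b$. The condition that it extend over $\infty$ is the vanishing of a set of Laurent coefficients, so it defines a closed substack. This substack is $Z\times_{\Bun_G(E)}(X/'I^u)$, because a bundle on $\C$ trivialized over $\C^*$ extends uniquely to $\mathbb P^1$ in this way. It has no automorphisms. Its diagonal is closed, because $I^u\subset G(\cA)$ is also cut out by conditions on Laurent coefficients. So it is a separated analytic space.
\end{proof}

\section{Affine character sheaves}

\subsection{The Hecke category and its cocenter}\label{ss:hecke}
We recall the standard properties of $\cH$, see \cite[\S2]{LNY} and \cite[\S2]{DT}. It is the colimit, over bounded $X$, of the categories of sheaves on $X/I^u$ that are locally constant on cells. It is monoidal under $!$-convolution. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the universal local system on $IwI/I^u\simeq T\times\C^{\ell(w)}$, with the usual shifts. The functor $\Hom(\Delta_w,-)$ is a stalk of the $!$-restriction to the cell, so the $\Delta_w$ are compact generators. The unit is $\Delta_e$. We have
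\[
\Delta_v*\Delta_w\simeq\Delta_{vw}\ \text{ if }\ell(vw)=\ell(v)+\ell(w),\qquad \Delta_w^{-1}\simeq\nabla_{w^{-1}} .
\]
The second identity reduces in rank one to $R\Gamma_c(\C,j_*F)=0$ for a local system $F$ on $\C^*$, which holds for every $k$. In particular $\cH$ is rigid. The category $\cH^{\otimes j}$ consists of the sheaves on the $j$-fold product that are locally constant on products of cells.

The automorphisms $g(z)\mapsto g(e^{t\log q}z)$, for $t\in\C$, preserve $I^u$ and every cell. Families of objects of $\cH$ that are locally constant in $t$ form a monoidal category, equivalent to $\cH$ by restriction to any value of $t$. So $\sigma$ is monoidally isomorphic to the identity of $\cH$. We may therefore compute $hh(\cH)$ by the $\sigma$-twisted cyclic bar construction. Its first face maps are
\[
\bar d_0(A_0\otimes A_1)=A_0*A_1,\qquad \bar d_1(A_0\otimes A_1)=A_1*\sigma(A_0).
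\]
By rigidity, $\tr$ has a continuous right adjoint, and the natural map
\begin{equation}\label{eq:monad}
\bar d_1\bar d_0^R\longrightarrow\tr^R\tr
\end{equation}
is an isomorphism; see \cite{BZN09}, \cite[\S3]{GKRV}.

For a straight pair $(J,x)$ and $u\in W_J$, we call $\Delta_{ux}$ a \emph{standard object}, and $\nabla_{ux}$ a \emph{costandard object}, of \emph{level} $\ell(x)$. The subcategory $hh(\cH)_{\le n}$ is generated under colimits and shifts by the traces of the standard objects of level at most $n$.

\begin{lem}\label{generate}
For every $n\ge-1$, the traces of the standard objects of level $\le n$ and of the costandard objects of level $>n$ generate $hh(\cH)$.
\end{lem}

\begin{proof}
We show by induction on $\ell(w)$ that $\tr\Delta_w$ lies in the subcategory they generate. If $\ell(sws)=\ell(w)$, then $\tr\Delta_w\simeq\tr\Delta_{sws}$. If $\ell(sws)<\ell(w)$, then $\tr\Delta_w\simeq\tr(\Delta_{sws}*\Delta_s*\Delta_s)$ is built from the traces of $\Delta_{sws}$ and $\Delta_{sw}$. By Theorem~\ref{HN} we are reduced to $w=ux$. Finally, the cone of $\Delta_w\to\nabla_w$ is built from the $\Delta_y$ with $y<w$.
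\end{proof}

\subsection{The functor}
Let $S_\bullet$ be the \v Cech nerve of $S=LG/'I^u\to LG/'LG$. Explicitly, $S_j$ is the quotient of $LG^{j+1}$ by $(I^u)^{j+1}$, acting by
\[
(g_0,\dots,g_j)\longmapsto(h_0g_0h_1^{-1},\,h_1g_1h_2^{-1},\dots,\,h_jg_j\sigma(h_0)^{-1}).
\]
The first face maps are $d_0(g_0,g_1)=g_0g_1$ and $d_1(g_0,g_1)=g_1\sigma(g_0)$. The projections $\delta_j:S_j\to(I^u\backslash LG/I^u)^{j+1}$ give a map of semi-simplicial objects in correspondences, from the twisted cyclic bar construction to $S_\bullet$. This is the usual construction for a convolution category, see \cite{BZN09,BZNP,Zhu}.

The nerve $S_\bullet$ maps to $\Bun_G(E)$, representably on bounded parts by Proposition~\ref{rep}. Pulling back along $\delta_j$ and taking $!$-direct images, we get a colimit-preserving functor
\[
\Phi:hh(\cH)\to Sh(\Bun_G(E)),\qquad \Phi(\tr A)=\pi_!\delta^*A .
\]

Let $(J,x)$ be a straight pair. By Lemma~\ref{straight}(2), an $I^u\times I^u$-equivariant sheaf $A_0$ on $O$ is the same as a sheaf on $N_J\backslash G_J\dot x/N_J$. Let $A$ be its extension by zero. Let $p:S\to LG/'\bP$ be the projection and $j:U\to LG/'\bP$ the inclusion. Base change and Proposition~\ref{levi}(1) give
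\begin{equation}\label{eq:std}
p_!\delta^*A\simeq j_!\lambda^*\ch A_0,\qquad \pi_!\delta^*A\simeq\Eis_\nu\Ind\ch A_0 .
\end{equation}
By Proposition~\ref{strata}(1), for every sheaf $F$ on $\Bun_G(E)$ we get
\begin{equation}\label{eq:corep}
\Hom(\Phi\tr\Delta_{ux},F)\simeq\Hom\big(\Delta_{ux}|_O,\ \hc\Res\iota_\nu^*F\big)[2\ell(x)] .
\end{equation}

\subsection{Morphisms in the cocenter}
For bounded $X$, restrict $d_0$ and $d_1$ to the part of $S_1$ where $g_0\in X$, and put $T_X=d_{1!}d_0^!$. Since $\pi d_0\simeq\pi d_1$, the counit for $d_0$ gives a map $\pi_!T_X\to\pi_!$.

\begin{prop}\label{hom}
Let $A'\in\cH$ have bounded support.
\begin{enumerate}
\item There are objects $A'_X\in\cH$ such that $\Hom(A,A'_X)\simeq\Hom(\delta^*A,T_X\delta^*A')$ for all $I^u\times I^u$-equivariant sheaves $A$ with bounded support, whether or not they lie in $\cH$.
\item For compact $A\in\cH$,
\[
\Hom(\tr A,\tr A')\simeq\colim_X\Hom(\delta^*A,T_X\delta^*A'),
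\]
and $\Phi$ acts on this complex through the maps $\pi_!T_X\to\pi_!$.
\item Suppose moreover that $A$ is a $!$-extension from a locally closed union of cells $O_1$, that $A'$ is a $*$-extension from such a union $O_2$, and that no twisted conjugacy class meets both $O_1$ and $O_2$. Then $\Hom(\tr A,\tr A')=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $d_0$ is a fibration with fiber $X/I^u$. So $K=d_0^!\delta^*A'$ is the sheaf
\[
(g_0,g_1)\longmapsto A'(g_0g_1)\otimes\omega_{X/I^u}(g_0).
\]
It descends to a finite-dimensional variety $(I^u\backslash X)\times(X'/I^u)$, with $X'$ bounded. There it is locally constant along left translation of $g_0$ and right translation of $g_1$ by $T$. It is also equivariant for $(g_0,g_1)\mapsto(g_0h^{-1},hg_1)$, $h\in I^u$.

Let $K_X\to K$ be its $*$-average for left translation of $g_1$ by $I^u$. All the above actions normalize this one, so $K_X$ keeps these properties. It is therefore equivariant for all four copies of $I^u$ and locally constant on products of cells. That is, $K_X\in\cH\otimes\cH$. Put $A'_X=\bar d_1K_X$, so that $\delta^*A'_X=d_{1!}K_X$.

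(1) The map $d_1$ is a $T$-torsor followed by a proper map, where $T$ acts by $(tg_0,g_1t^{-1})$. On sheaves that are locally constant along this action, $d_{1!}\simeq d_{1*}[-\dim T]$. This applies to $K$ and $K_X$. The sheaf $d_1^*\delta^*A=A(g_1\sigma(g_0))$ has finite level and is equivariant for left translation of $g_1$. So it is left orthogonal to the cone of $K_X\to K$. This proves (1).

(2) For compact $D\in\cH\otimes\cH$ and large $X$,
\[
\Hom(D,K_X)=\Hom(\delta_1^*D,d_0^!\delta^*A')=\Hom(\bar d_0D,A').
\]
Hence $\colim_XK_X=\bar d_0^RA'$, with counit induced by that of $d_0$. Now (2) follows from \eqref{eq:monad} and (1). The description of $\Phi$ holds because \eqref{eq:monad} is adjoint to $\tr\bar d_1\bar d_0^R\simeq\tr\bar d_0\bar d_0^R\to\tr$.

(3) Up to shift, the term of the colimit indexed by $X$ is $\Hom(d_{0!}d_1^*\delta^*A,\delta^*A')$. Both arguments have finite level, and the first has zero stalks over $O_2$.
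\end{proof}

\subsection{Costandard objects}

\begin{prop}\label{vanish}
Let $A'=\nabla_{u'x'}$ be a costandard object. Then $F=\Phi(\tr A')$ vanishes outside the stratum $\Bun^{\nu'}$, and $F$ is nilpotent.
\end{prop}

\begin{proof}
Put $n'=\ell(x')$. By Lemma~\ref{straight}(3),(4) and Proposition~\ref{levi}(1), the boundary $\overline{O'}-O'$ maps to $\Bun^{<n'}$. So outside $\Bun^{<n'}$ the sheaf $F$ agrees with $\Eis_{\nu'}\Ind\ch(A'|_{O'})$, by \eqref{eq:std}. In view of Propositions~\ref{horo}(2), \ref{indres}(1) and \ref{strata}, both claims will follow once we show that $F$ vanishes on $\Bun^{<n'}$.

Assume inductively that $F$ vanishes on $\Bun^{<n}$, where $n<n'$. Let $\cE$ lie in a stratum of codimension $n$. By Proposition~\ref{charts}(3), there is a straight pair $(J,x)$ with $\ell(x)=n$, and a point $g\in G_J\dot x$ in a non-resonant chart, such that $\cE\simeq\cE_g$. Fix $a\in J$.

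\emph{Step 1: uniformization at infinity.} Let $\bP_\infty^u$ be the group of germs at $z=\infty$ defined by the negative eigenspaces of $\partial_a$. Let $\Gamma=\bP^u_\infty\cap G[z^{\pm1}]$. The results of Section 4 apply at $\infty$, with $z$, $g\sigma$ and $x$ replaced by their inverses. Since the chart is non-resonant, Propositions~\ref{levi}(1) and \ref{charts}(1) give
\[
V:=\bP_\infty^ug\bP_\infty^u/'\bP_\infty^u\simeq\sfm^{-1}(\cE_g)\simeq\C^n .
\]
The complement of the origin maps to $\Bun^{<n}$. By induction and base change,
\[
F_\cE\simeq R\Gamma_c(V,F)\simeq R\Gamma_c(V\times_{\Bun_G(E)}S,\ \delta^*A').
\]

A point of this fiber product is a bundle $\mathcal F$ on $\mathbb P^1$, with an $I^u$-level structure at $0$ and a $\bP^u_\infty$-level structure at $\infty$, together with a meromorphic isomorphism $\sigma^*\mathcal F\simeq\mathcal F$. This isomorphism is regular on $\C^*$ and has type $g$ at $\infty$. Forget it, and map to the stack of bundles with level structures. It suffices to show that the $!$-direct image of $\delta^*A'$ along this map has zero stalks.

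By the Birkhoff decomposition, every $\mathcal F$ has a transition function $h=l\dot v$, with $l\in G_J$ and $v$ minimal in $W_Jv$. The finite-dimensional unipotent group $Y=\Gamma\cap\dot x^{-1}\bP^u\dot x$ satisfies $\bP^u_\infty g\bP^u_\infty\simeq\bP^u_\infty\times gY$. So the fiber over $\mathcal F$ is $\Gamma g\Gamma\simeq\Gamma\times gY$, and the sheaf on it is $\gamma\mapsto A'(h^{-1}\gamma\sigma(h))$. The group $G_J$ normalizes $\Gamma$, and $\sigma(\dot v)\in T\dot v$. We are therefore reduced to showing that
\begin{equation}\label{eq:goal}
R\Gamma_c\big(\Gamma g_1\Gamma,\ \gamma\mapsto A'(\dot v^{-1}\gamma\dot v)\big)=0\qquad\text{for all }g_1\in G_J\dot x .
\end{equation}
The sheaf here is supported on a finite-dimensional variety, because the poles of $\gamma$ are bounded at both $0$ and $\infty$.

\emph{Step 2: removing $v$.} Put $A''=\nabla_v*A'*\nabla_{v^{-1}}$, so that $A'\simeq\Delta_{v^{-1}}*A''*\Delta_v$. Let $N_v$ be the unipotent group generated by the negative affine roots $\beta$ with $v^{-1}\beta>0$. We have $I^u\dot vI^u=I^uN_v\dot v\cdot$ with $N_v\dot v\subset\dot vI^u$, and $I^u\dot v^{-1}I^u=\dot v^{-1}N_vI^u$. Up to shift, the convolution formula thus identifies $A'(\dot v^{-1}\gamma\dot v)$ with the $!$-direct image of $A''(y_1\gamma y_2)$ over $(y_1,y_2)\in N_v\times N_v$.

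Since $v$ is minimal in $W_Jv$, we have $N_v\subset\Gamma$. These translations therefore preserve $\Gamma g_1\Gamma$. So, up to shift, the left side of \eqref{eq:goal} is $R\Gamma_c(\Gamma g_1\Gamma,A'')$.

The $!$-restriction of $A''$ to $\overline O$ is zero. Indeed, for a cell $IwI\subset\overline O$,
\[
\Hom(\Delta_w,A'')\simeq\Hom(\Delta_{v^{-1}}*\Delta_w*\Delta_v,\ A').
\]
The convolution on the right has zero stalks outside $I\cdot\dot v^{-1}IwI\sigma(\dot v)\cdot I$. The middle set consists of twisted conjugates of points of $IwI$, on which $\sfn\le n<n'$. It therefore misses $O'$, and so does its saturation. Since $A'$ is a $*$-extension from $O'$, the Hom vanishes.

\emph{Step 3: contraction.} We have $\Gamma g_1\Gamma\simeq\Gamma\times g_1Y$ and $g_1Y\subset O$. So it suffices to show $R\Gamma_c(\Gamma y,A'')=0$ for every $y\in O$. By the Birkhoff decomposition and right $I^u$-equivariance, we may assume $y=\gamma l\dot w$, with $\gamma\in\Gamma$, $l\in G_J$ and $w\in\tW$.

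Follow $\rot_a(t)$ by the right translation by $T$ that makes $\dot w$ a fixed point. This flow preserves all cells, fixes $G_J\dot w$ pointwise, and contracts $\Gamma G_J\dot w$ onto $G_J\dot w$ as $t\to\infty$. In particular $l\dot w\in\overline O$, and so $G_J\dot w\subset\overline O$.

Now $A''$ descends to $\bP^u\backslash LG$, in which $\Gamma G_J\dot w$ is open. Its support in this open set embeds equivariantly in the product of $G_J\dot w$ and a finite-dimensional space of matrix polynomials. By (S2), its $!$-direct image to $G_J\dot w$ equals its $!$-restriction to $G_J\dot w$, which is zero by Step 2. The stalk of this direct image at $l\dot w$ is $R\Gamma_c(\Gamma y,A'')$.
\end{proof}

\subsection{Standard objects of equal level}

\begin{prop}\label{equal}
Let $A=\Delta_{ux}$ and $A'=\Delta_{u'x'}$ be standard objects of the same level. Then $\Phi$ induces an isomorphism $\Hom(\tr A,\tr A')\simeq\Hom(\Phi\tr A,\Phi\tr A')$.
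\end{prop}

\begin{proof}
If $\bar\nu\ne\bar\nu'$, the left side vanishes by Propositions~\ref{hom}(3) and \ref{levi}(2) and Lemma~\ref{straight}(3), applied with $O_2=\overline{O'}$. The right side vanishes by \eqref{eq:std} and Proposition~\ref{strata}(1). So assume $\bar\nu=\bar\nu'$. Put $K=\ch(A|_O)$ and $F'=\lambda'^*\ch(A'|_{O'})$.

\emph{Step 1: passing to parahoric level.} The bounded sets with $\bP'X\bP=X$ are cofinal. For such $X$, consider the triples $(g,g',h)$ with $h\in X$ and $g'=h\cdot g$, modulo $\bP\times\bP'$. This stack has projections $e$ to $LG/'\bP$ and $e'$ to $LG/'\bP'$. Both are fibrations with projective fibers. Since $p$ is smooth and $e'$ is a fibration, base change gives
\[
T_X\simeq p^!e_*e'^!p'_! .
\]
By Lemma~\ref{straight}(3), no point of $\overline{O'}-O'$ is twisted conjugate to a point of $O$. So over $U$ only the substack $Z_X=e^{-1}(U)\cap e'^{-1}(U')$ contributes, and it is proper over $U$. Put $F_X=e_*e'^!F'\in Sh(U)$, computed on $Z_X$. By \eqref{eq:std},
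\begin{equation}\label{eq:step1}
\Hom(\delta^*A,T_X\delta^*A')\simeq\Hom(\lambda^*K,F_X)\simeq\Hom(A|_O,\hc\lambda_*F_X).
\end{equation}
The same computation applies to the extension by zero of any equivariant sheaf on $O$. Comparing with Proposition~\ref{hom}(1), we see that $\hc\lambda_*F_X$ is the $!$-restriction of $A'_X$ to $O$. It is thus monodromic, and $\lambda_*F_X$ is nilpotent by Proposition~\ref{horo}(2). By Propositions~\ref{hom}(2), \ref{horo}(3) and \ref{indres}(2), the colimit over $X$ can now be taken inside:
\[
\Hom(\tr A,\tr A')\simeq\Hom(\lambda^*K,\ \colim_XF_X).
\]

\emph{Step 2: the colimit.} By Proposition~\ref{levi}(2), the $Z_X$ are closed substacks of $Z=U\times_{\cP_\nu}U'$, and every point of $Z$ has a neighborhood contained in some $Z_X$. We claim that the natural map $\colim_XF_X\to\rho^!\rho'_!F'$ is an isomorphism.

By Proposition~\ref{indres}(1), locally on $\cP_\nu$ the map $\rho'$ is a disjoint union of proper maps $\rho'_i$. Correspondingly $Z=\coprod_iZ_i$, with each $Z_i$ proper over $U$. Locally on $U$, each $Z_i$ lies in some $Z_X$, and each $Z_X$ meets only finitely many $Z_i$. Proper base change then gives
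\[
\colim_XF_X\simeq\bigoplus_i\rho^!\rho'_{i*}F'.
\]
Each $\rho'_{i*}F'$ is the pullback under $\sfm$ of a nilpotent sheaf. So $\rho^!$ commutes with this sum, by (S3). This proves the claim.

\emph{Step 3.} We have shown that $\Hom(\tr A,\tr A')\simeq\Hom(\rho_!\lambda^*K,\rho'_!F')$. The isomorphism is direct image of cohomological correspondences to $\cP_\nu$. By Proposition~\ref{hom}(2), $\Phi$ is direct image of the same correspondences to $\Bun_G(E)$, so it is this isomorphism followed by $\sfp_!$. Both $\rho_!\lambda^*K$ and $\rho'_!F'$ are pulled back along $\sfm$. On such sheaves $\sfp_!$ is fully faithful, because $\sfm^*$ and $\Eis_\nu=\sfp_!\sfm^*$ are.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
The functor $\Phi$ is an equivalence from $hh(\cH)$ to $Sh_\N(\Bun_G(E))$. It identifies $hh(\cH)_{\le n}$ with $Sh_\N(\Bun^{\le n})$, embedded by extension by zero.
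\end{thm}

\begin{proof}
By Lemma~\ref{generate} with $n=-1$, the traces of costandard objects generate $hh(\cH)$. So $\Phi$ takes values in nilpotent sheaves, by Proposition~\ref{vanish}.

Let $A$ be a standard object of level $n$. Then $\tr A$ is compact. Its image $\Phi\tr A$ is compact in $Sh_\N(\Bun_G(E))$, by \eqref{eq:corep} and Propositions~\ref{strata}(2), \ref{indres}(3) and \ref{horo}(3). Hence the objects $D$ for which
\[
\Hom(\tr A,D)\longrightarrow\Hom(\Phi\tr A,\Phi D)
\]
is an isomorphism are closed under colimits. We test this on the generators $D=\tr A'$ of Lemma~\ref{generate}.
\begin{itemize}
\item Let $A'$ be standard of level $<n$. The left side vanishes by Proposition~\ref{hom}(3), with $O_2=\overline{O'}$. The right side vanishes by \eqref{eq:corep}, since $\Phi D$ is zero outside $\Bun^{<n}$.
\item Let $A'$ be standard of level $n$. This is Proposition~\ref{equal}.
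\item Let $A'$ be costandard of level $>n$. The left side vanishes by Proposition~\ref{hom}(3), with $O_2=O'$. The right side vanishes by \eqref{eq:corep} and Proposition~\ref{vanish}.
\end{itemize}
The objects $\tr A$ generate $hh(\cH)$, so $\Phi$ is fully faithful.

Now let $F$ be a nilpotent sheaf that is right orthogonal to $\Phi\tr A$ for all standard $A$ of level $\le n$. For a straight pair with $\ell(x)\le n$, the sheaf $\hc\Res\iota_\nu^*F$ is monodromic. By \eqref{eq:corep} it is right orthogonal to all $\Delta_{ux}|_O$, so it vanishes. Propositions~\ref{horo}(1) and \ref{indres}(4) then show that $F$ vanishes on $\Bun^{\le n}$.

Letting $n$ vary, we see that the image of $\Phi$ has zero right orthogonal, so $\Phi$ is essentially surjective. For fixed $n$, the image of $hh(\cH)_{\le n}$ consists of sheaves that vanish outside $\Bun^{\le n}$, by \eqref{eq:std}. The same argument shows that it contains all nilpotent sheaves with this property. By Proposition~\ref{strata}(2), these are exactly the extensions by zero of nilpotent sheaves on $\Bun^{\le n}$.
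\end{proof}

\begin{rmk}\label{rmk:LN}
Let $G$ be semisimple and simply-connected, and take $x=1$. Formula \eqref{eq:corep} says that $\Phi\circ\tr$, restricted to $\cH_J$, is left adjoint to $F\mapsto\hc\Res(F|_{G_E})$. The sheaf $\Res(F|_{G_E})$ on $G_J/'G_J$ is nilpotent, and it agrees with the pullback of $F$ over the non-resonant locus. After the inversion $g\mapsto g^{-1}$, which relates our conventions to those of \cite{LN}, this locus contains their open set $G_J^{se}$ of elements with small eigenvalues. So $\Res(F|_{G_E})$ is the $J$-component of the equivalence \eqref{eq:LN}.
\end{rmk}

\appendix

\section{Analytic stacks}\label{app}

We follow \cite[Appendix A]{LN}, working on the site of reduced complex analytic spaces. For any stack $\mathcal Y$, the category $Sh(\mathcal Y)$ is the limit of the categories $Sh(Y)$ over all maps from spaces $Y\to\mathcal Y$. Pullback is always defined. The functor $f_!$ is defined, with base change, for maps representable by separated analytic spaces. These functors assemble into a lax monoidal functor on correspondences \cite{HM}. For maps of analytic stacks we also have $f_*$, and in the representable case $f^!$. If $f$ is a locally trivial fibration whose fiber is a variety, then $f^!=f^*\otimes\omega_f$.

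Schubert varieties lift locally to Laurent polynomial loops. So for bounded $X$, the quotient $X/I^u$ is the usual enhanced Schubert variety, and $\cH$ is the same for convergent and for formal loops. All our functors on quotients of $LG^j$ are first defined for bounded supports, and then extended by colimits.

The groups $I^u$ and $\bP^u$, and their congruence subgroups, are contracted to the identity by $\rot_a(t)$, $t\in\C$, for a suitable rational $a$ and after replacing $t$ by a power. Pullback along $\mathcal Y\times\C\to\mathcal Y$ is fully faithful. By homotopy invariance and descent, so is pullback along a torsor for any of these groups. Equivariance for them is therefore a property of a sheaf, and morphisms of equivariant sheaves can be computed after forgetting it. A sheaf on a product of bounded sets has \emph{finite level} if it descends to the quotient by a congruence subgroup. Morphisms between sheaves of finite level can be computed on any sufficiently deep such quotient, which is a finite-dimensional variety.

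\end{document}
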